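\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Example}{Example}[section]
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}
\newcommand{\one}{\mathbf 1}
\newcommand{\cv}{\circledast}
\newcommand{\mon}{\vartriangleright}
\newcommand{\gr}{\mathfrak g}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title[Factorization of free convolutions]{Factorization of free convolutions of singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Subordination computes a free convolution from its factors. In this paper, we determine to what extent the factors can be recovered, for free additive and multiplicative convolutions. A free convolution of $n$ singular measures and an infinitely divisible measure determines the infinitely divisible factor, the number $n$ and the cardinalities of the supports. The number of possibilities for the factors is bounded in terms of $n$. Uniqueness first fails for three factors, and every such failure is an `elliptic relation'. For finitely supported measures and any number of factors, we prove that all relations are generated by elliptic ones and by `sporadic' ones, which come from measures with a bounded number of atoms. The proofs identify free convolution with addition of indicator functions of subgroups of a monodromy group. We also construct isospectral free products of finite graphs whose factors have different spectral distributions.
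\end{abstract}
\maketitle

\section{Introduction}

Sums and products of free random variables lead to the convolutions $\boxplus$ and $\boxtimes$ of their distributions. Both can be computed by the subordination property of Voiculescu [24] and Biane [10]. Lenczewski [15] realized multiplicative subordination by operators, used it to decompose $\mu_1\boxtimes\mu_2$ into monotone and orthogonal convolutions, and related it to walks on free products of graphs (see [2] for the additive case). We study the inverse problem. Does a free convolution determine its factors? In particular, can one hear the factors of a free product of graphs?

Some restriction is necessary, since a semicircle law even has non-semicircular factors [8]. Chistyakov and G\"otze [11] proved a Khintchine type theorem on the existence of factorizations into indecomposable measures, and criteria for indecomposability are given in [9,11]. Free deconvolution [3] recovers one factor when the other is known. Here all factors, and their number, are unknown.

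We treat three semigroups $(\mathcal M,\cv)$ together. Let $G_\mu$ be the Cauchy transform of $\mu$ and let
\begin{equation}\tag{1.1}
\psi_\mu(z)=\int\frac{zt}{1-zt}\,d\mu(t),\qquad \eta_\mu=\frac{\psi_\mu}{1+\psi_\mu}.
\end{equation}
In each case we have a domain $X$, a self-map $F_\mu$ of $X$ and a positive function $h$ on $X$:
\begin{center}
\begin{tabular}{clcccc}
 & probability measures in $\mathcal M$ & $\cv$ & $X$ & $F_\mu$ & $h(w)$\\ \hline
(A) & on $\mathbb R$ & $\boxplus$ & $\mathbb C^+$ & $1/G_\mu$ & $\operatorname{Im}w$\\
(B) & on $(0,\infty)$ & $\boxtimes$ & $\mathbb C^+$ & $\eta_\mu$ & $\arg w$\\
(C) & on $\mathbb T$, with non-zero mean & $\boxtimes$ & $\mathbb D$ & $\eta_\mu$ & $-\log|w|$
\end{tabular}
\end{center}
If $K_\mu$ is the principal branch of $F_\mu^{-1}$, then the transform
\begin{equation}\tag{1.2}
u_\mu=h\circ K_\mu-h
\end{equation}
satisfies $u_{\mu\cv\nu}=u_\mu+u_\nu$. Moreover, $u_\mu=u_\nu$ exactly when $\mu=\nu\cv\delta_a$ for some $a$. We then call $\mu$ and $\nu$ {\it equivalent} and write $\mu\sim\nu$. The monotone convolution $\theta\mon\beta$, due to Muraki in case (A) and to Bercovici [5] in the other cases, is defined by $F_{\theta\mon\beta}=F_\theta\circ F_\beta$.

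Let $\mathcal S\subset\mathcal M$ consist of the measures which are singular with respect to Lebesgue measure and are not point masses. Let $\deg\mu\in\{2,3,\ldots,\infty\}$ be the number of points in the support of $\mu\in\mathcal S$. By a {\it relation} we understand an identity
\begin{equation}\tag{1.3}
t_1u_{\mu_1}+\ldots+t_ku_{\mu_k}=0,\qquad \mu_i\in\mathcal S,\quad t_i\in\mathbb R .
\end{equation}
Two factorizations of the same measure give a relation. We construct an infinite family of {\it elliptic relations} from dihedral groups acting on an annulus. The smallest one has three factors on each side, with $2$, $4$ and $4$ atoms. Our main results can be summarized as follows.

\medskip
{\sc Factorization theorem.}
{\it Suppose that
\begin{equation}\tag{1.4}
\alpha\cv\mu_1\cv\ldots\cv\mu_n=\alpha'\cv\nu_1\cv\ldots\cv\nu_m,
\end{equation}
where $\alpha,\alpha'\in\mathcal M$ are $\cv$-infinitely divisible and $\mu_i,\nu_j\in\mathcal S$. Then $\alpha\sim\alpha'$, $n=m$, and $\deg\mu_i=\deg\nu_i$ after reordering. For given $\mu_1,\ldots,\mu_n$, the number of possibilities for $\nu_1,\ldots,\nu_n$, up to order and equivalence, is bounded in terms of $n$ alone. If $n\leq3$, then either the factors agree up to order and equivalence, or $n=3$ and they form an elliptic relation.}

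\medskip
{\sc Classification theorem.}
{\it There is an absolute constant $N$ such that every relation between finitely supported measures is a linear combination of elliptic relations and of `sporadic' relations, that is, relations
\begin{equation}\tag{1.5}
\sum_it_iu_{\theta\mon\beta_i}=0\qquad\text{with}\qquad\sum_it_iu_{\beta_i}=0,\quad\deg\beta_i\leq N,
\end{equation}
where $\theta\in\mathcal M$ is finitely supported.}

\medskip
Sporadic relations cannot be omitted: the Fano plane gives one with seven factors on each side. The Classification Theorem depends on the classification of finite simple groups through M\"uller's theorem [16], whereas the Factorization Theorem does not. We do not compute $N$ or list the sporadic relations. For four or more factors of infinite support we obtain an exact criterion (Theorem 4.1), but no classification.

The two theorems parallel Ritt's theorems on composition of polynomials [20] and their versions for finite Blaschke products [18]. Our criterion belongs to the same circle of ideas as the constructions of Gassmann and Sunada [23] and the idempotent relations of Kani and Rosen [14]. The groups behind our two smallest examples are known from the Davenport--Lewis--Schinzel problem on the reducibility of $f(x)-g(y)$, studied by Fried [13] and recently solved by Behajaina, K\"onig and Neftin [4]. From that subject we borrow the use of the boundary cycle and of block kernels. The non-principal sheets of the algebraic curve of a free convolution of finitely supported measures have recently been described by Watanabe [25].

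In Section 2, we collect the properties of the transforms. In Section 3, we construct a monodromy group for a family of inner functions. In Section 4, we express relations in terms of this group and derive the invariants of a factorization. Section 5 treats elliptic relations and three factors. The group theory behind the Classification Theorem is developed in Section 6, and the theorem is proved in Section 7. Section 8 contains the applications to graphs.

\section{Preliminaries}

For the following facts we refer to [6,7] and [11, Section 2]. The maps $F_\mu$, $\mu\in\mathcal M$, are exactly the holomorphic self-maps $F$ of $X$ which are {\it normalized}:
\begin{enumerate}
\item[(A)] $F(z)/z\to1$ as $z\to\infty$ non-tangentially,
\item[(B)] $F$ extends analytically to an increasing bijection of $(-\infty,0)$,
\item[(C)] $F(0)=0\neq F'(0)$.
\end{enumerate}
The {\it principal branch} $K_\mu$ is the right inverse of $F_\mu$ with the same normalization. Finitely many principal branches have a common domain $\Lambda\subset X$. It is a truncated cone, the upper part of a neighborhood of $(-\infty,0)$, or a disc about $0$, respectively. We write $w\to*$ if $w\in\Lambda$ tends to $\infty$, $-1$ or $0$, respectively. Then
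\begin{equation}\tag{2.1}
u_\mu(w)=o(h(w))\quad\text{as }w\to*.
\end{equation}
Additivity of $u_\mu$ follows from additivity of $K_\mu(w)-w$ in case (A), and from multiplicativity of $K_\mu(w)/w$ in cases (B) and (C). By the free L\'evy--Khintchine formulas, $u_\alpha$ extends harmonically to $X$ if $\alpha$ is infinitely divisible.

By Fatou's theorem, $\mu$ is singular if and only if $F_\mu$ is {\it inner}, that is, almost all its boundary values lie in $\partial X$. The support of $\mu$ has $d<\infty$ points if and only if $F_\mu$ is a proper map of degree $d$. By Frostman's theorem, an inner function which takes almost every value exactly $d$ times is such a map.

\begin{Lemma}
Let $\Phi$ be a proper holomorphic map from a conformal disc $S$ onto $X$, with a holomorphic right inverse $\kappa:\Lambda\to S$. Then there are a finitely supported $\nu\in\mathcal M$ and a conformal map $\pi:S\to X$ such that $\Phi=F_\nu\circ\pi$ and $K_\nu=\pi\circ\kappa$.
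\end{Lemma}
\pf In suitable coordinates $\Phi$ is a finite Blaschke product, so it is unramified on the boundary. Thus $\kappa$ selects a boundary point over $\infty$, a boundary arc over $[-\infty,0]$, or a non-critical point over $0$, respectively. We move it to $\infty$, to $[-\infty,0]$ or to $0$, and rescale in case (A). Then $\Phi\circ\pi^{-1}$ is normalized.\eop

Let $\gr$ be the Green function of $X$, with singularity $-\log|z-\zeta|$. For functions $f$ on $\Lambda$, let $\mathcal Lf$ denote
$$
\lim_{y\to\infty}\frac y2f(iy),\qquad \frac12\int_{-\infty}^0\lim_{\varepsilon\downarrow0}\frac{f(x+i\varepsilon)}{\varepsilon}\,dx,\qquad f(0),
$$
respectively. This functional is linear and positive. The explicit form of $\gr$ and the normalization of $K_\mu$ give, for every $\mu\in\mathcal M$,
\begin{equation}\tag{2.2}
\mathcal L\,\gr(z,K_\mu(\cdot))=h(z).
\end{equation}

\begin{Lemma}
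If $z\neq z'$ and $F_\mu(z)=F_\mu(z')=w$, then $h(z)+h(z')\leq h(w)$.
\end{Lemma}
\pf By the maximum principle, $\gr(z,\zeta)+\gr(z',\zeta)\leq\gr(w,F_\mu(\zeta))$. Put $\zeta=K_\mu(\cdot)$ and apply (2.2) to $\mu$ and to the unit of $\mathcal M$.\eop

\section{Monodromy of inner functions}

Fix $\mu_1,\ldots,\mu_k\in\mathcal S$ and write $F_i,K_i,u_i$ for their transforms. An inner function may have a dense set of singular values, so its monodromy is not defined by a fundamental group. We use generic paths instead. By a {\it lift} of a path through $F_i$ we mean a path which avoids the critical points of $F_i$ and is mapped onto the given one. If a path has a lift, then all nearby paths have nearby lifts.

\begin{Definition}
{\rm A path in $X$ is {\it admissible} if it avoids the critical values of all $F_i$ (and the point $0$ in case (C)), and if both the path and its reverse lift through every $F_i$ from every preimage of the initial point.}
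\end{Definition}

\begin{Lemma}
For almost every $(w_0,w)\in X^2$, the admissible paths from $w_0$ to $w$ are uniformly dense among all paths in $X$ from $w_0$ to $w$.
\end{Lemma}
\pf Let $Z_t$ be Brownian motion started at a non-critical point $z$ of $F_i$ and killed on leaving $X$. Almost surely it misses the critical points. The process $F_i(Z_t)$ is a time-changed Brownian motion, and it tends to $\partial X$ at the killing time since $F_i$ is inner (L\'evy and Doob; see [12]). Hence Brownian motion started at $F_i(z)$ almost surely lifts from $z$ during its whole life in $X$, and the lift is a time change of $Z_t$.

Now consider Brownian paths of duration $1$ which stay in $X$, with the initial point distributed according to area. The fibers and the sets of critical values are countable, and this measure on paths is invariant under time reversal. Hence almost every path is admissible. It remains to condition on the endpoints, since a Brownian bridge charges every neighborhood of a path with the same endpoints.\eop

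Fix $w_0\in\Lambda$ such that the conclusion holds for almost every $w$. Admissible loops at $w_0$ are then dense among all loops at $w_0$, and they are closed under concatenation and reversal. They induce a group $\Gamma$ of permutations of the disjoint union of the fibers $F_i^{-1}(w_0)$. This group is transitive on each fiber: join two points of the fiber by a path, project it and approximate the resulting loop. Let
\begin{equation}\tag{3.1}
H_i=H_{\mu_i}=\{\gamma\in\Gamma:\ \gamma K_i(w_0)=K_i(w_0)\}.
\end{equation}

Let $S$ be a disc or an annulus and let $\Phi=F_i\circ\pi$, where $\pi:S\to X$ is proper and holomorphic. Assume that every critical value of $\Phi$ is a critical value of one of $F_1,\ldots,F_k$. Admissible paths then lift through $\Phi$ as well.

\begin{Lemma}
Let $s\in\Phi^{-1}(w_0)$ and $z\in F_j^{-1}(w_0)$. If every admissible loop which fixes $s$ also fixes $z$, then there is a unique holomorphic $B:S\to X$ with $F_j\circ B=\Phi$ and $B(s)=z$. If $\Phi=F_i$ and the stabilizer of $s$ has finite index $d$ in that of $z$, then $B$ is proper of degree $d$.
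\end{Lemma}
\pf The two conditions define a germ $B$ at $s$. Let $U\subset S$ be the open set of points to which it can be continued with values in $X$. By the proof of Lemma 3.1, Brownian motion in $S$ started at $s$ almost surely stays in $U$. Thus $S\setminus U$ is polar.

Consider continuations along two paths with a common endpoint. After a small perturbation, the paths avoid the critical points of $\Phi$, and Lemma 3.1 applies to their images under $\Phi$. Hence we may assume that these images are admissible. Together they form a loop which fixes $s$, and therefore fixes $z$. So the two continuations agree. Since $X$ is conformally a disc, $B$ extends across the polar set.

If $\Phi=F_i$, then $B$ is inner. It intertwines the lifts of admissible paths, so it takes almost every value $d$ times.\eop

\begin{Corollary}
We have $[\Gamma:H_i]=\deg\mu_i$, and $H_i=H_j$ if and only if $\mu_i\sim\mu_j$. Moreover, every finite subgroup of $N_\Gamma(H_i)/H_i$ is cyclic.
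\end{Corollary}
\pf Almost all fibers of $F_i$ have $[\Gamma:H_i]$ points, which gives the first assertion. If $H_i=H_j$, then $K_j=B\circ K_i$ for an automorphism $B$ of $X$. By the normalization, $B$ is a translation, a dilation or a rotation, respectively, so $\mu_i\sim\mu_j$. The converse is clear. Finally, Lemma 3.2 identifies $N_\Gamma(H_i)/H_i$ with the group of automorphisms of $X$ preserving $F_i$, and finite groups of automorphisms of a disc are cyclic.\eop

\section{Relations and their invariants}

We can now translate free convolution into addition of indicator functions.

\begin{Theorem}
For real $t_1,\ldots,t_k$, the following conditions are equivalent:
\begin{enumerate}
\item $\sum t_iu_i=0$,
\item $\sum t_iu_i$ extends to a harmonic function on $X$,
\item the function $\sum t_i\one_{H_i}$ is constant on $\Gamma$.
\end{enumerate}
\end{Theorem}
\pf Clearly (1) implies (2). Assume (2), denote the extension by $f$, and let $\gamma\in\Gamma$. Continue the branches $K_i$ along $\gamma$, and then along an admissible path in $\Lambda$ from $w_0$ to $w$. This is possible for almost every $w\in\Lambda$. The resulting values $z_i$ satisfy
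$$
\sum t_i\bigl(h(z_i)-h(w)\bigr)=f(w).
$$
We have $z_i=K_i(w)$ exactly when $\gamma\in H_i$. For the other indices, Lemma 2.2 gives $0\leq h(z_i)\leq-u_i(w)$. Divide by $h(w)$ and let $w\to*$. By (2.1), we obtain $\sum t_i\one_{H_i}(\gamma)=\sum t_i$.

Assume (3). Take a path which begins and ends in $\Lambda$ and which lifts through each $F_i$ from the principal branch. Let $\varepsilon_i=1$ if the $i$-th lift ends on the principal branch, and $\varepsilon_i=0$ otherwise. Closing the path in $\Lambda$ and approximating by admissible loops, we get $\sum t_i\varepsilon_i=\sum t_i$. We apply this to Brownian motion $B_t$ started at $w\in\Lambda$ and killed at its exit time $\tau$ from $X$. Its lifts are time-changed killed Brownian motions. Hence, for continuous $\phi$ with compact support in $\Lambda$,
$$
\mathbb E\int_0^\tau\phi(B_t)\varepsilon_i(t)\,dt=\frac1\pi\int_\Lambda\phi(w')\,\gr(K_i(w),K_i(w'))\,dA(w').
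$$
Therefore $\sum t_i\,\gr(K_i(w),K_i(w'))=(\sum t_i)\,\gr(w,w')$. Applying $\mathcal L$ in the variable $w'$ and using (2.2), we get (1).\eop

The next lemma separates subgroups of very different sizes. We use B.~H.~Neumann's theorem [17]: if a group is covered by $k$ cosets of subgroups, then one of these subgroups has index at most $k$.

\begin{Lemma}
Let $H_1,\ldots,H_k$ be subgroups of a group, with $\sum t_i\one_{H_i}=0$. Then the indices can be divided into classes $C$ such that $\sum_{i\in C}t_i\one_{H_i}=0$, and $H_C=\bigcap_{i\in C}H_i$ has index at most $M_k$ in each $H_i$, $i\in C$. Here $M_k$ depends only on $k$.
\end{Lemma}
\pf We may assume $k\geq2$. Put $T_0=1$ and $T_{r+1}=kT_r^k$. For some $r\leq k^2$, none of the numbers $[H_i:H_i\cap H_j]$ lies in $(T_r,T_{r+1}]$. Write $i\preceq j$ if this number is at most $T_r$. Since $T_r^2\leq T_{r+1}$, this is a preorder. Let $C$ be a maximal equivalence class. Then $[H_i:H_C]\leq T_r^k$ for $i\in C$, and therefore $[H_C:H_C\cap H_j]>k$ for $j\notin C$. By Neumann's theorem, every coset $gH_C$ has a point outside all $H_j$, $j\notin C$. The sum over $C$ is constant on the coset and vanishes at that point, so it is zero. Remove $C$ and repeat.\eop

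\begin{Theorem}
In every relation {\rm (1.3)} and for each $d\in\{2,3,\ldots,\infty\}$, the coefficients of the measures of degree $d$ add up to zero. In particular, $\sum t_i\one_{H_i}=0$. The terms of finite degree form a relation by themselves.
\end{Theorem}
\pf Apply Lemma 4.1 to $\sum t_i\one_{H_i}-(\sum t_i)\one_\Gamma=0$. No class contains subgroups of both finite and infinite index. Hence the terms of infinite degree add up to zero. This proves the last assertion, and evaluation at the identity settles $d=\infty$.

Take an admissible loop $c$ close to a circle which encloses the critical values of all $F_i$ of finite degree. It acts on their fibers as a full cycle. Thus $c^j\in H_i$ exactly when $\deg\mu_i$ divides $j$. Evaluation at $c,c^2,c^3,\ldots$ gives the assertion for finite $d$.\eop

\begin{Corollary}
If {\rm (1.4)} holds, then $\alpha\sim\alpha'$, $n=m$, and the degrees agree up to order. For given $\mu_1,\ldots,\mu_n$, the number of possible equivalence classes of $\nu_j$ is bounded in terms of $n$.
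\end{Corollary}
\pf The function $\sum u_{\mu_i}-\sum u_{\nu_j}=u_{\alpha'}-u_\alpha$ extends harmonically to $X$. By Theorem 4.1 it vanishes, and Theorem 4.2 gives the first assertion.

Any finite number of factorizations can be included in one family, with one group $\Gamma$. Apply Lemma 4.1 to $\sum\one_{H_{\mu_i}}=\sum\one_{H_{\nu_j}}$. Fix $j$, and let $J$ be the set of $i$ such that $H_{\mu_i}$ is in the class of $H_{\nu_j}$. This class contains equally many subgroups from both sides. Comparing the sets where its two sums are maximal, and where they are positive, we get
$$
\bigcap_{i\in J}H_{\mu_i}\subset H_{\nu_j}\subset\bigcup_{i\in J}H_{\mu_i}.
$$
The union consists of at most $nM_{2n}$ cosets of the intersection. This leaves at most $2^{n+nM_{2n}}$ possibilities for $H_{\nu_j}$, and Corollary 3.1 applies.\eop

\section{Elliptic relations}

The automorphisms of an annulus $\mathbb A=\{r<|\zeta|<1/r\}$ are the rotations and the {\it inversions} $\zeta\mapsto b/\zeta$, $|b|=1$. A finite group $E$ of automorphisms which contains an inversion is dihedral, and $\mathbb A/E$ is a disc. Let $E^-$ denote the set of inversions in $E$.

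\begin{Definition}
{\rm Let $D$ be such a group and let $\Phi:\mathbb A\to X$ be a $D$-invariant holomorphic map with a right inverse $\kappa$ on $\Lambda$. For a subgroup $E\subset D$ containing an inversion, let $\mu_E$ denote a measure in $\mathcal S$ such that $\Phi=F_{\mu_E}\circ\pi_E$ and $K_{\mu_E}=\pi_E\circ\kappa$, where $\pi_E:\mathbb A\to X$ is a quotient map for $E$. An {\it elliptic relation} is the identity
\begin{equation}\tag{5.1}
\mu_{E'}\cv\mathop{\cv}_{s\in E^-}\mu_{\langle s\rangle}\ \sim\ \mu_E\cv\mathop{\cv}_{s\in E'^-}\mu_{\langle s\rangle},
\end{equation}
where $E\neq E'$ are two such subgroups of the same order $2m\geq4$.}
\end{Definition}

If $\Phi$ is a quotient map for $D$, then all these measures exist by Lemma 2.1. Up to coordinates, their transforms are Chebyshev--Blaschke products [18], which are parametrized by elliptic functions.

\begin{Proposition}
The identity {\rm (5.1)} holds whenever the measures in it exist.
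\end{Proposition}
\pf Distinct inversions have no common fixed point. So each critical value of $\Phi$ is a critical value of some $F_{\mu_{\langle s\rangle}}$, and admissible loops lift through $\Phi$. Such a loop belongs to $H_{\mu_E}$ exactly when it sends $\kappa(w_0)$ into $E\kappa(w_0)$. On $D$ we have
\begin{equation}\tag{5.2}
\sum_{s\in E^-}\one_{\langle s\rangle}-\one_E=m\one_{\{1\}}-\one_{C_m},
\end{equation}
where $C_m$ is the rotation group of order $m$. The right side is the same for $E$ and $E'$, so Theorem 4.1 applies.\eop

The following result completes the proof of the Factorization Theorem. We use Scorza's theorem [21]: if a group is the union of three proper subgroups, then they are the preimages of the three subgroups of order two in a Klein four-group quotient.

\begin{Theorem}
Let $\mu_1\cv\ldots\cv\mu_n\sim\nu_1\cv\ldots\cv\nu_n$, with factors in $\mathcal S$ and $n\leq3$. Then either the factors agree up to order and equivalence, or $n=3$ and this is an elliptic relation with $m=2$.
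\end{Theorem}
\pf Put $H_i=H_{\mu_i}$ and $L_j=H_{\nu_j}$, so that $\sum\one_{H_i}=\sum\one_{L_j}$. After cancellation we may assume that $n\geq1$ and no $H_i$ equals an $L_j$. Call one of these subgroups {\it split} if it is not contained in a subgroup from the other side. The maximal ones are split. A split subgroup is the union of its $n$ intersections with the other side, and no group is the union of two proper subgroups. Hence $n=3$.

Let $I=\bigcap H_i=\bigcap L_j$, and call the index of $I$ in a subgroup its {\it size}. By Scorza's theorem, a split subgroup is a Klein four-group modulo $I$, and it meets the three subgroups of the other side in three distinct subgroups of size $2$. The remaining subgroups are properly contained in split ones, so they have size $1$ or $2$. The sizes have the same sum on both sides. We may assume that $L_3$ is split.

{\it Case 1: no $H_i$ is split.} All $H_i$ have size $2$, so $L_1=L_2=I$. Then $L_3/L_1$ is a Klein four-group, contrary to Corollary 3.1.

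In the other cases all sizes are $2$ or $4$, so both sides have equally many split subgroups.

{\it Case 2: two on each side.} The subgroup $H_i$ of size $2$ lies in both split $L_j$. An element of $H_i\setminus I$ then lies in two of the $L_j$ and in only one of the $H_i$, which is impossible.

{\it Case 3: three on each side.} Now $I$ is normal in all six subgroups. Let $x_{ij}$ generate $(H_i\cap L_j)/I$. Each row and each column of $(x_{ij})$ consists of the involutions of a Klein four-group. As in the Mermin--Peres square,
$$
x_{11}x_{12}x_{21}x_{22}=x_{13}x_{23}=x_{33}=x_{31}x_{32}=x_{11}x_{21}x_{12}x_{22}.
$$
Thus $x_{12}$ and $x_{21}$ commute, and by symmetry all $x_{ij}$ commute. Hence $H_2$ normalizes $H_1$ and $H_1H_2/H_1\cong H_2/I$, again contrary to Corollary 3.1.

{\it Case 4: one on each side,} say $H_3$ and $L_3$. Then $H_1,H_2$ have index $2$ in $L_3$, the subgroups $L_1,L_2$ have index $2$ in $H_3$, and $H_1\cap H_2=I=L_1\cap L_2$. By Lemma 3.2, $F_{\mu_i}=F_{\nu_3}\circ J_i$ for $i=1,2$, where $J_i$ is proper of degree $2$ and $J_i\circ K_{\mu_i}=K_{\nu_3}$. The critical values of $J_1$ and $J_2$ differ, because $H_1\neq H_2$. Therefore
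$$
\mathbb A=\{(z_1,z_2)\in X^2:\ J_1(z_1)=J_2(z_2)\}
$$
is a double cover of a disc branched at two points, that is, an annulus. Put $\Phi(z_1,z_2)=F_{\mu_1}(z_1)$ and $\kappa=(K_{\mu_1},K_{\mu_2})$. The critical values of $\Phi$ are critical values of $F_{\mu_1}$ or $F_{\mu_2}$, and the stabilizer of $\kappa(w_0)$ is $I$. The deck involutions of the two coordinate projections commute and have fixed points. So they are inversions generating a group $E$ of order $4$, and $\nu_3=\mu_E$.

The measures $\nu_1,\nu_2,\mu_3$ give $\mathbb A',\Phi',\kappa',E'$ in the same way. Apply Lemma 3.2 to each coordinate, in both directions. This identifies $(\mathbb A',\Phi',\kappa')$ with $(\mathbb A,\Phi,\kappa)$. The group $D$ generated by $E$ and $E'$ preserves the non-constant map $\Phi$, so it is finite. Since $L_3\neq H_3$, we have $E\neq E'$, and we obtain (5.1).\eop

\begin{Example}
{\rm In case (A), let $b(k,a)$ be the two-point measure with $F(z)=z-k/(z-a)$. Let $A>B>0$, $P=(A-B)^2$ and $Q=(A+B)^2$. Then
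\begin{align*}
&\bigl(b(4AB,a)\mon b(A^2,a)\bigr)\boxplus\bigl(b(4AB,a)\mon b(B^2,a)\bigr)\boxplus b(Q,a)\\
&\quad=\bigl(b(Q,a)\mon b(AB,a+\sqrt P)\bigr)\boxplus\bigl(b(Q,a)\mon b(AB,a-\sqrt P)\bigr)\boxplus b(4AB,a).
\end{align*}
To check this directly, shift the variables so that $a=0$. For large real $w$, let $x,y$ be the large solutions of $x-4AB/x=w=y-Q/y$. Since $2K_{b(k,a)}(x)=x+a+\sqrt{(x-a)^2+4k}$, the identity reduces to
$$
\sqrt{x^2+4A^2}+\sqrt{x^2+4B^2}=\sqrt{(y-\sqrt P)^2+4AB}+\sqrt{(y+\sqrt P)^2+4AB}.
$$
Denote the left side by $2s$. Then $x^2=(s^2-P)(s^2-Q)/s^2$, and substitution shows that $y=xs^2/(s^2-P)$. Hence $(y\mp\sqrt P)^2+4AB=(s\mp y\sqrt P/s)^2$, so the right side is also $2s$.}
\end{Example}

\section{Disc subgroups and their representations}

Let $Y\to X$ be a finite connected Galois branched covering of a disc, with group $G$. Choose branch cycles $\sigma_1,\ldots,\sigma_r$. They generate $G$, and their product $c$ is the boundary loop. For a subgroup $L$, the boundary components of $Y/L$ correspond to the cycles of $c$ on $G/L$. All modules are finite dimensional and unitary. Put
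\begin{equation}\tag{6.1}
\chi_G(V)=\dim V-\sum_i\codim V^{\sigma_i},
\end{equation}
where superscripts denote fixed vectors (compare Scott [22]). Clearly $\chi_G(V)\leq\dim V^G$. By the Riemann--Hurwitz formula, $\chi_G(\mathbb C[G/L])$ is the Euler characteristic of $Y/L$.

\begin{Definition}
{\rm We call $L$ a {\it disc subgroup} if $Y/L$ is a disc.}
\end{Definition}

Conjugates and overgroups of disc subgroups are disc subgroups. For a disc subgroup $L$, the covering $Y\to Y/L$ is again of the above kind, with group $L$ and boundary loop $c_L=c^{[G:L]}$. So $L$ has its own branch cycles and its own function $\chi_L$.

Let $H$ be a disc subgroup of index $d>1$. Then $c$ is a $d$-cycle on $G/H$. Hence $G=\langle c\rangle H=H\langle c\rangle$, the element $c$ has simple spectrum on $\mathbb C[G/H]$, and this module is multiplicity free. Since $\chi_G(\mathbb C[G/H])=1$, each non-trivial irreducible constituent has $\chi_G=0$.

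\begin{Definition}
{\rm The {\it top module} of $H$ is the irreducible constituent $V$ of $\mathbb C[G/H]$ on which $c$ has the eigenvalue $e^{2\pi i/d}$. We denote by $\ell_H$ the line $V^H$, and by $P_H$ the orthogonal projection onto it.}
\end{Definition}

A non-zero $v\in\ell_H$ is cyclic for $c$. So its stabilizer is exactly $H$, and the kernel of $V$ is the core of $H$.

Suppose that $G$ permutes the summands of a module. If $\sigma_i$ has a cycle of length $l$ on the summands, then the restriction of $\sigma_i^l$ to a summand in that cycle is called the {\it return} of the cycle.

\begin{Lemma}
Let $V$ be irreducible with $\chi_G(V)=0$. Suppose that $G$ permutes the summands of a decomposition of $V$, and let $L$ be the stabilizer of a summand $U$. Then one of the following holds:
\begin{enumerate}
\item $L$ is a disc subgroup, $c$ is transitive on the summands, and $\chi_L(U)=0$; if $\dim U=1$, exactly one return is non-trivial;
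\item $Y/L$ is an annulus, $c$ has two cycles on the summands, all returns are trivial, and $\dim U=1$.
\end{enumerate}
\end{Lemma}
\pf Let $\rho$ be the sum of the codimensions of the fixed spaces of all returns. Computing (6.1) cycle by cycle, we get $0=\chi_G(\mathbb C[G/L])\dim U-\rho$. Thus $Y/L$ is a disc and $\rho=\dim U$, or it is an annulus and $\rho=0$. The returns are the local monodromies of the irreducible $L$-module $U$ over $Y/L$. In the second case this module therefore factors through $\pi_1(Y/L)=\mathbb Z$.\eop

\begin{Lemma}
Let $V$ be irreducible with $\chi_G(V)=0$. Suppose that its restriction to a normal subgroup $R$ is a multiple of one irreducible module of dimension at least $2$. Then $R$ is irreducible on $V$, or $\dim V=4$.
\end{Lemma}
\pf Suppose that $R$ is reducible. By Clifford theory, $V=V_1\otimes V_2$ and $\sigma_i=a_i\otimes b_i$, where the unitary families $(a_i)$ and $(b_i)$ are irreducible in dimensions at least $2$. Let $x_i$ be the largest multiplicity of an eigenvalue of $a_i$, divided by $\dim V_1$. Then $\dim V^{\sigma_i}\leq x_i\dim V$. The $a_i$ have no common eigenvector, so $\sum(1-x_i)\geq1$. As $\chi_G(V)=0$, all these inequalities are equalities. Hence the inverse of each eigenvalue of $b_i$ is an eigenvalue of $a_i$ of maximal multiplicity. The same holds with $a_i$ and $b_i$ interchanged.

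Therefore $a_i$ and $b_i$ have the same number $k_i$ of eigenvalues, and $x_i=1/k_i$. From $\sum(1-1/k_i)=1$ we see that two of the $k_i$ equal $2$ and the others equal $1$. Two projections can act irreducibly only in dimension at most $2$. Hence $\dim V_1=\dim V_2=2$.\eop

We are ready for the main group-theoretic result.

\begin{Proposition}
There is an absolute constant $N$ with the following property. Let $V$ be a faithful $G$-module with $\dim V\geq2$, such that the set $\mathcal H$ of disc subgroups with top module $V$ is non-empty. Assume that the lines $\ell_H$, $H\in\mathcal H$, cannot be divided into two mutually orthogonal non-empty families. Then one of the following holds:
\begin{enumerate}
\item[(a)] exactly two branch cycles are non-trivial, and both are involutions;
\item[(b)] $|G|\leq N$;
\item[(c)] the projections $P_H$, $H\in\mathcal H$, are linearly independent.
\end{enumerate}
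\end{Proposition}
\pf The set $\mathcal H$ is closed under conjugation. So the assumption gives:

\smallskip
$(*)$ {\it if $G$ permutes the summands of an orthogonal decomposition of $V$ and each $\ell_H$ lies in a summand, then there is only one summand.}
\smallskip

Let $Z$ be the group of scalars in $G$. Take $H\in\mathcal H$ and $0\neq v\in\ell_H$. The $G$-orbit of $v$ is $\{c^jv\}$, and $c^jv\in\ell_H$ forces $c^j$ to be scalar. Hence $Z\subset\langle c\rangle$, and the stabilizer of $\ell_H$ is $HZ$, of index $m=[\langle c\rangle:Z]\geq2$. Since $G=H\langle c\rangle$,
\begin{equation}\tag{6.2}
\text{the $G$-conjugates of a power of $c$ are its $H$-conjugates.}
\end{equation}

For a normal subgroup $R\supset Z$ we use the notation
$$
M=HR,\qquad W=\operatorname{span}Rv,\qquad R_0=R\cap HZ,\qquad e=[M:HZ]=[R:R_0].
$$
The element $c_M$ permutes the $e$ lines of $R\ell_H$ cyclically. The $M$-module $W$ is generated by $v$ and has $\dim W^H=1$, so it is irreducible. It is a constituent of $\mathbb C[M/H]$. Thus $c_M$ has simple spectrum on $W$, and $\chi_M(W)=0$ if $W$ is non-trivial. Also $V=\sum_jc^jW$.

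If $R/Z$ is an elementary abelian $p$-group, then $M$ acts on $R/R_0=\mathbb F_p^a$ by affine maps, and one of them is a full cycle. For $a\geq1$, a unipotent matrix of size $a+1$ can have order $p^a$ only if $p^{a-1}<a+1$. Hence
\begin{equation}\tag{6.3}
e\in\{1,p,4\}.
\end{equation}
If, in addition, $R$ is abelian, write $v=\sum_{x\in S}v_x$, where the $v_x\neq0$ are eigenvectors for distinct characters $x$ of $R$. We call $S$ the {\it support} of $H$. The $v_x$ form a basis of $W$, which $H$ permutes transitively. The characters in $S$ all agree exactly on $R_0$. On monomial matrices, the product of the non-zero entries is a homomorphism, which we call the {\it weight}. The weight of a branch cycle is the product of its returns.

\smallskip
{\it Step 1. If a non-scalar power $\gamma$ of $c$ commutes with its conjugates, then {\rm (a)} or {\rm (b)} holds.}

We may assume that $\gamma$ has prime order $p$ modulo $Z$. Let $R$ be generated by $Z$ and the conjugates of $\gamma$. Then $R$ is abelian and $R/Z$ is an elementary abelian $p$-group. Let $\Omega$ be the set of characters of $R$ in $V$. Their values at $\gamma$ are preserved by $c$, so $c$ is not transitive on $\Omega$. By Lemma 6.1, the eigenspaces of $R$ are lines, all returns are trivial, and $c$ has two orbits $\Omega_1,\Omega_2$. On them $\gamma$ takes values $\lambda_1\neq\lambda_2$.

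The $G$-translates of a support $S$ are its $\langle c\rangle$-translates, and they cover $\Omega$ uniformly. Hence
\begin{equation}\tag{6.4}
|S\cap\Omega_1|:|S\cap\Omega_2|=|\Omega_1|:|\Omega_2|.
\end{equation}
In particular, $\gamma\notin R_0$. If $e=p$, then $R=R_0\langle\gamma\rangle$, and so $|S|=2$.

Let $e=4$. Then $\lambda_2=-\lambda_1$, and $|S|\geq3$ since $R/R_0$ is not cyclic. An affine $4$-cycle is not a translation. So conjugation by $c_M$ is non-trivial on $R/R_0$, and it fixes $\gamma$. Thus $c_Mrc_M^{-1}=r\gamma r_0$ for some $r\notin R_0\langle\gamma\rangle$ and $r_0\in R_0$. For $x\in S$, the number $x(\gamma)x(r_0)$ is $\pm1$, and it is $1$ exactly when $c_M$ fixes $x$. If $|S|=4$, then $c_M$ has exactly two fixed points and hence three cycles on $S$. This contradicts Lemma 6.1 for the $M$-module $W$. So $|S|=3$, and by the same lemma $c_M$ interchanges the two elements with equal values at $\gamma$.

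By (6.4), all supports have the same size. We claim that they partition $\Omega$. By (6.2), all conjugates of $\gamma$ have the same determinant on $W$. Hence the character $\prod_{x\in S}x$ of $R$ does not depend on $H$. For $|S|=2$ this proves the claim. For $|S|=3$, say $|\Omega_2|=2|\Omega_1|$. The two elements of $S\cap\Omega_2$ are interchanged by a power of $c$, so they are antipodal on the cycle $\Omega_2$, and they determine the third element. Thus there are at most $|\Omega_1|=|\Omega|/3$ supports. Since they cover $\Omega$, the claim follows.

By $(*)$, we have $V=W$. If $\dim V=2$, then the annulus is a double cover with two branch points, and the returns are trivial. This gives (a).

If $\dim V=3$, then $H$ acts faithfully on $\Omega$ as $S_3$. So the diagonal subgroup $\Delta$ of $G$ has order $[G:H]=|\langle c\rangle|$, and $\langle c^2\rangle$ has index $2$ in $\Delta$. The squares of elements of $\Delta$ therefore lie in $\langle c^2\rangle$ and have equal entries on $\Omega_2$. They form a normal subgroup of $G$, so they are scalar. All elements of $G$ have weight $1$, so these scalars have order dividing $3$. Hence $c^{12}=1$ and $|G|\leq72$.

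\smallskip
From now on we assume that there is no $\gamma$ as in Step 1. In view of (6.2) and $V=\sum c^jW$, this has the following consequence:

\smallskip
$(**)$ {\it if the $H$-conjugates of a power of $c_M$ commute on $W$, then this power is scalar on $W$.}
\smallskip

{\it Step 2. Every abelian normal subgroup of $G$ is scalar.}

Otherwise there is a non-scalar abelian normal $R\supset Z$ such that $R/Z$ is an elementary abelian $p$-group. By $(*)$, some $H$ has a support with $|S|\geq2$. We apply Lemma 6.1 to the $M$-module $W=\bigoplus\mathbb Cv_x$.

Suppose that $c_M$ has two cycles on $S$, of lengths $s_1,s_2$ with least common multiple $l$. Then $c_M^l$ and its $H$-conjugates are diagonal on $W$, so $c_M^l$ is scalar there by $(**)$. The spectra of $c_M$ on the two cycles are cosets of the groups of $s_1$-th and $s_2$-th roots of unity. They lie in one coset of the $l$-th roots of unity, so they intersect. This contradicts simplicity of the spectrum.

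Thus $c_M$ is transitive on $S$. Its $|S|$-th power is scalar on $W$, so $e\leq|S|$. Hence $S$ consists of all $e$ extensions to $R$ of a character of $R_0$. It is an affine space over $\mathbb F_p$, on which $M$ acts affinely. After a choice of origin, each element of $M=RH$ acts on $W$ as
\begin{equation}\tag{6.5}
z\,\psi\,\pi,
\end{equation}
where $z$ is a scalar, $\psi$ is the diagonal matrix given by a character of the additive group $S$, and $\pi$ is the permutation matrix of an affine map.

Exactly one return of the branch cycles of $M$ is non-trivial. Call it $\varepsilon$. Taking weights, we see that $c_M^e=\varepsilon$ on $W$. By the argument used for $Z$, every scalar by which an element of $M$ acts on $W$ is a power of $\varepsilon$. Now $c_M^{e/p}$ acts on $S$ as a non-zero translation. Its commutator with a suitable element of $R$ acts on $W$ as a primitive $p$-th root of unity. Therefore
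\begin{equation}\tag{6.6}
p\ \text{divides the order of}\ \varepsilon.
\end{equation}

Write the branch cycle carrying $\varepsilon$ in the form (6.5). If $\pi$ were a full cycle, then, by the Riemann--Hurwitz formula, all other branch cycles would be trivial on $W$, which would be reducible. By (6.3), the following possibilities remain.
\begin{enumerate}
\item[(i)] $e=p$, and $\pi$ has order $o>1$ dividing $p-1$. Take its fixed point as the origin. The points of each other cycle add up to zero, so the returns are $z,z^o,\ldots,z^o$. Hence $\varepsilon=z$ and $z^o=1$, contrary to (6.6).
\item[(ii)] $e=p$ and $\pi=1$. The number of non-trivial returns is $0$, $p-1$ or $p$. Hence $p=2$ and $z\psi$ has entries $1,-1$. The only other branch cycle which is non-trivial on $W$ is a transposition with trivial return. So $M$ acts on $W$ as a dihedral group and $c_M$ as a non-scalar rotation, contrary to $(**)$.
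\item[(iii)] $e=4$. The entries of $\psi$ are $\pm1$, with product $1$. If $\pi$ is the identity or a double transposition, the returns come in equal pairs. If $\pi$ is a transposition, they have the form $x,y,xy$. In neither case can exactly one be non-trivial. If $\pi$ is a $3$-cycle, they have the form $x,x^3$. Then $\varepsilon$ has order $3$, contrary to (6.6).
\end{enumerate}
This completes Step 2.

It now suffices, for (b), to bound $\dim V$. Indeed, Jordan's theorem then gives an abelian normal subgroup of bounded index, so $[G:Z]$ is bounded. Each $\sigma_i$ has a non-zero fixed vector, since otherwise (6.1) would make $G$ cyclic. So $\sigma_i^{[G:Z]}=1$. Taking determinants, we get $|Z|\leq[G:Z]\dim V$.

\smallskip
{\it Step 3. Minimal overgroups.}

The core of $HZ$ fixes lines which span $V$. It is therefore abelian, and equals $Z$. Let $M$ be a minimal overgroup of $HZ$, let $e=[M:HZ]$, and let $\Pi$ be the primitive group induced on $M/HZ$. By Riemann's existence theorem, $\Pi$ is the monodromy group of an indecomposable polynomial. M\"uller's classification [16] implies that one of the following holds:
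\begin{enumerate}
\item[(S)] $\Pi\subset\mathrm{AGL}_1(p)$ with $e=p$, or $\Pi=S_4$ with $e=4$ (we then put $p=2$);
\item[(N)] the socle $T$ of $\Pi$ is non-abelian, simple and doubly transitive, $\Pi/T$ is solvable, and either $e\leq31$ or $T=A_e$.
\end{enumerate}
The core $K$ of $M$ contains $c_M$. The group $K/Z$ embeds in $\Pi^{m/e}$ through its action on the blocks of $G/HZ$. Let $R$ consist of the elements of $K$ which act through the socle on every block. It is normal in $G$. In case (S), $R/Z$ is an elementary abelian $p$-group, and $R$ contains $c_M^{e/p}\notin Z$. In case (N), $R$ contains the last term of the derived series of $K$. So $R/Z$ is a subdirect product of copies of $T$. Hence $R/Z\cong T^k$, and $G$ permutes the factors transitively. In both cases $M=HR$, in agreement with our notation.

Suppose that (S) occurs for some $H$ and $M$. By Step 2, the center of $R$ is $Z$. As $R/Z$ is abelian, $V$ is a multiple of one irreducible $R$-module of dimension $|R/Z|^{1/2}$. By Lemma 6.2, either $\dim V=4$, or $R$ is irreducible and $V=W$ has dimension at most $e$. So (b) holds unless $e=p\geq5$, $\dim V=p$ and $|R/Z|=p^2$.

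In this last case, take $r\in R\setminus\langle c_M\rangle Z$. Conjugation by $c$ fixes $c_M$ and the commutator $[r,c_M]$. Hence $crc^{-1}=rc_M^az$ with $z\in Z$. Since $r^p\in Z$ and $p$ is odd, taking $p$-th powers gives $c_M^{ap}z^p=1$. Thus $c^p$ commutes with $r$ and $c_M$, so it is scalar. Then $m=p$, and $G/Z$ acts faithfully on $p$ points. This is impossible, since $p^2$ divides $|G/Z|$.

\smallskip
{\it Step 4. The case when {\rm (N)} holds for all $H$ and $M$.}

Fix $H,M,R$. Let $R_1,\ldots,R_k$ be the perfect subgroups covering the factors of $R/Z$. All but one of them, say $R_1$, fix the lines of $R\ell_H$. Being perfect, they act trivially on $W$. The group $M$ normalizes $R_1$, so $W^{R_1}=0$. Since $V=\sum c^jW$, we obtain an orthogonal decomposition
\begin{equation}\tag{6.7}
V=\bigoplus_{j=1}^k(V^{R_j})^\perp,
\end{equation}
and $\ell_H$ lies in one summand.

Take any $H'\in\mathcal H$. The core of $H'Z$ is $Z$, so we can choose a minimal overgroup $M'$ of $H'Z$ inside $H'R$. Let $R'$ be the group attached to it in Step 3. Both $R/Z$ and $R'/Z$ are minimal normal subgroups of $G/Z$. If they were different, they would commute. As $R$ is transitive on $H'R/H'Z$, the group $R'$ would then induce a semiregular group on this set. But $R'$ is doubly transitive on the orbit $M'/H'Z$, which has at least five points. Hence $R'=R$, and $\ell_{H'}$ also lies in a summand of (6.7). By $(*)$, $k=1$.

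Let $e\leq31$. The irreducible $R$-constituents of $V$ have dimensions between $2$ and $31$, and there are at most $|T|$ isotypic components. By Lemma 6.1, the stabilizer $L$ of a component $U$ is a disc subgroup with $\chi_L(U)=0$. By Lemma 6.2, $\dim U\leq31$. So $\dim V$ is bounded and (b) holds.

Let $e>31$. Then $R_1$ is $A_e$ or its double cover. The preimage of $A_{e-1}$ in $R_1$ is perfect, so it fixes $v$. Hence $W$ is the standard module of $A_e$, of dimension $e-1$. Its class is invariant under automorphisms, so $V$ is a multiple of $W$, and $V=W$ by Lemma 6.2. Since $R'=R$, the same argument applies to every $H'\in\mathcal H$. Thus each $\ell_{H'}$ is one of the $e$ lines fixed by the point stabilizers of $A_e$. The Gram matrix of the projections onto these lines has entries $1$ on the diagonal and $(e-1)^{-2}$ elsewhere. It is invertible, and $\ell_{H'}$ determines $H'$, so (c) holds.\eop

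\section{Classification of relations}

To pass from top modules to indicator functions, we use a theorem of Pakovich and Muzychuk [19, Theorem 3.1]. Suppose that a finite group $G$ has an element acting as a full cycle on $G/H$. Then the orthogonal complement in $\mathbb Q[G/H]$ of all submodules $\mathbb Q[G/L]$, $L\supsetneq H$, is irreducible over $\mathbb Q$.

\begin{Lemma}
Let $H_i$ be disc subgroups of index $d$ with a common top module $V$, and let $\sum t_iP_{H_i}=0$ with rational $t_i$. Then $\sum t_i\one_{H_i}$ is a rational combination of indicator functions of proper overgroups of the $H_i$.
\end{Lemma}
\pf Put $p_L=|L|^{-1}\sum_{g\in L}g\in\mathbb Q[G]$. For a disc subgroup $H$, the algebra $p_H\mathbb Q[G]p_H$ is commutative, since $\mathbb C[G/H]$ is multiplicity free. So $p_Lp_{L'}=p_{\langle L,L'\rangle}$ for overgroups $L,L'$ of $H$. Hence the projection
$$
q_H=\prod_{L\supsetneq H}(p_H-p_L)
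$$
equals $p_H$ plus a combination of the $p_L$, $L\supsetneq H$. It acts as $P_H$ on the top module. By the quoted theorem, it vanishes on every irreducible module which is not Galois conjugate to the top module. The element $\sum t_iq_{H_i}\in\mathbb Q[G]$ vanishes on $V$, hence on its Galois conjugates, hence on all irreducible modules. So it is zero.\eop

\begin{Theorem}
The Classification Theorem holds, with the constant $N$ of Proposition 6.1.
\end{Theorem}
\pf For finitely supported measures, $G=\Gamma$ is the group of the common Galois closure of the coverings $F_{\mu_i}$, and the $H_{\mu_i}$ are disc subgroups. By Theorems 4.1 and 4.2, we have to study formal combinations $\sum t_i[H_i]$ of disc subgroups with $\sum t_i\one_{H_i}=0$. These equations have integer coefficients, so we may assume that the $t_i$ are rational.

Call such a combination {\it bounded} if its subgroups have index at most $N$ in one disc subgroup $L$. Call it {\it dihedral} if they lie between a disc subgroup $L$ and a normal subgroup $L_0$ of $L$ for which $Y/L_0$ is an annulus.

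\smallskip
{\it Claim. Under the assumptions of Lemma 7.1, there is a sum of bounded and dihedral combinations which equals $\sum t_i[H_i]$ plus terms of index less than $d$.}
\smallskip

We use induction on $d$. We may assume that the $H_i$ are distinct and the $t_i$ are non-zero, and we pass to the quotient by the kernel of $V$. If $\dim V=1$, there is only one possible $H_i$, and nothing to prove. Otherwise, join two lines $\ell_H$, $H\in\mathcal H$, if they are not orthogonal.

Suppose that this graph is disconnected. The spans of its components form an orthogonal decomposition of $V$ whose summands are permuted by $G$. The equation $\sum t_iP_{H_i}=0$ splits accordingly. The stabilizer $L$ of a summand $U$ contains every $H_i$ with $\ell_{H_i}\subset U$. So $L$ is a proper disc subgroup, and $V=\bigoplus c^jU$. Therefore $c_L$ has the eigenvalue $e^{2\pi i[G:L]/d}$ on $U$. Thus $U$ is the top module of these $H_i$ in $L$, and the induction hypothesis applies.

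If the graph is connected, we use Proposition 6.1. In case (c) there is nothing to prove. In case (b), Lemma 7.1 gives a bounded combination. In case (a), the Galois covering is an annulus by the Riemann--Hurwitz formula, and Lemma 7.1 gives a dihedral combination. This proves the Claim.

\smallskip
Now let $\sum t_i\one_{H_i}=0$, let $d>1$ be the largest index which occurs, and let $V$ be the top module of a subgroup of that index. If $V^{H_i}\neq0$, then $d$ divides $[G:H_i]$. So $H_i$ has index $d$ and top module $V$. Letting our function act on $V$, we get $\sum t_iP_{H_i}=0$, summed over these $i$. The Claim removes these terms at the cost of terms of smaller index. After finitely many steps, our combination is a sum of bounded and dihedral ones.

It remains to return to measures. Let $I$ be the intersection of the original subgroups. Every subgroup used above contains $I$. So does $L_0$ in a non-trivial dihedral step, because it is the intersection of two of the $H_i$. The principal branches give a section of $Y/I$ over $\Lambda$. Hence Lemma 2.1 attaches a measure to every disc subgroup containing $I$.

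In a bounded combination, the coefficient of $L$ is zero and the coefficients add up to zero, as we see by evaluating at $c_L$ and at the identity. Let $\theta$ be the measure attached to $L$. The other measures have transforms $F_\theta\circ B_i$, where $B_i$ is normalized and has degree at most $N$. So they have the form $\theta\mon\beta_i$. Since $u_{\theta\mon\beta}=u_\beta\circ K_\theta+u_\theta$, we obtain (1.5).

In a dihedral combination, put $D=L/L_0$. The disc subgroups correspond to the subgroups $E\subset D$ containing an inversion. Write the combination as
$$
\sum_{s\in D^-}x_s[\langle s\rangle]+\sum_{|E|\geq4}y_E\Bigl(\sum_{s\in E^-}[\langle s\rangle]-[E]\Bigr).
$$
By (5.2), evaluation at the inversions gives $x_s=0$. Evaluation at the rotations then gives $\sum_{|E|=2m}y_E=0$ for each $m$. So the combination is a linear combination of elliptic relations.\eop

It follows that a generic factor with many atoms is always recognized, whatever the other factors are.

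\begin{Corollary}
Let $\mu\in\mathcal S$ have finite degree $d>N$, and let the critical points of $F_\mu$ in $X$ be simple, with distinct values. Then both sides of {\rm (1.4)} contain the same number of factors $\mu_i$, $\nu_j$ equivalent to $\mu$.
\end{Corollary}
\pf The factors of finite degree form a relation, by Corollary 4.1 and Theorem 4.2. The monodromy group of $F_\mu$ is transitive and generated by transpositions, so it is $S_d$. Thus $F_\mu$ is indecomposable, its monodromy is not dihedral, and its degree exceeds $N$. Hence $\mu$ occurs in no elliptic or sporadic relation.\eop

\begin{Example}
{\rm The group $\mathrm{PSL}_3(2)$ is generated by three involutions whose product has order $7$. This triple is classical in the study of $f(x)-g(y)$; see [4,13]. Take it as a system of branch cycles, with branch points outside $\Lambda$. Each involution acts as a product of two transpositions on the points, and also on the lines, of the Fano plane. So the stabilizers of points and of lines are disc subgroups. By Lemma 2.1, they give fourteen pairwise inequivalent measures $\mu_x$, $\nu_l$ with seven atoms. Every group element fixes as many points as lines. Hence, in each of the cases (A), (B), (C),
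$$
\mathop{\cv}_{\text{points }x}\mu_x\ \sim\ \mathop{\cv}_{\text{lines }l}\nu_l .
$$
The monodromy groups are primitive and not solvable, so this relation is not a combination of elliptic ones.}
\end{Example}

\section{Free products of graphs}

The spectral distribution of a rooted graph is the spectral measure of its adjacency matrix at the root. The free product $\mathcal G_1*\mathcal G_2$ corresponds to the convolution $\boxplus$ of spectral distributions [2]. The comb product $\mathcal G_1\mon\mathcal G_2$, in which a copy of $\mathcal G_2$ is attached to every vertex of $\mathcal G_1$, corresponds to the monotone convolution [1].

\begin{Corollary}
Consider finite connected rooted graphs with at least two vertices and without loops. The spectral distribution of $\mathcal G_1*\ldots*\mathcal G_n$ determines $n$, and it determines the spectral distributions of the factors up to a number of possibilities bounded in terms of $n$.
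\end{Corollary}
\pf The spectral distributions of the factors belong to $\mathcal S$ and have mean zero. So equivalence means equality, and the Factorization Theorem applies.\eop

The multiplicative case has a similar reading. By [15], the numbers of rooted alternating double return walks on $\mathcal G_1*\mathcal G_2$ are the coefficients of $\eta_{\mu_1\boxtimes\mu_2}$. For finite graphs with positive definite adjacency matrices (loops are now allowed), these numbers therefore determine $\mu_1$ and $\mu_2$ up to order and dilation. We close by showing that the ambiguity in Corollary 8.1 occurs for three simple graphs.

\begin{Example}
{\rm The cone over an $a$-regular graph with $k$ vertices, rooted at the apex, has spectral distribution $b(k,a)$. Let $\mathcal W_k$ be the cone over a $k$-cycle, $\mathcal K$ the cone over $K_{3,3}$, and $\mathcal F$ the cone over three disjoint edges. Example 5.1 with $A=3$, $B=2$ and $a=2$ shows that
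$$
(\mathcal W_{24}\mon\mathcal W_9)*(\mathcal W_{24}\mon\mathcal W_4)*\mathcal W_{25}
\quad\text{and}\quad
(\mathcal W_{25}\mon\mathcal K)*(\mathcal W_{25}\mon\mathcal F)*\mathcal W_{24}
$$
have the same spectral distribution. Thus they have equally many closed walks of every length at the root. The root degrees of the factors are $33,28,25$ in the first product and $31,31,24$ in the second. So no factor of one product is isospectral to a factor of the other.}
\end{Example}

\end{document}
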